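\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Zeroth $\mathbb{A}^1$-homology over deeply ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{motivic homotopy theory, $R$-equivalence, wild ramification}
\subjclass[2020]{Primary 14M22; Secondary 14F42, 14G20}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\st}{st}
\newcommand{\A}{{\mathbb{A}^1}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hcal}{\mathcal{H}}
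\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}

\begin{document}

\begin{abstract}
We compute the zeroth $\mathbb{A}^1$-homology group of a variety with potentially good, separably rationally connected reduction over a deeply ramified henselian field, allowing arbitrary wild ramification.
We deduce that such a variety has exactly one $R$-equivalence class over $\mathbb{Q}_p^{\mathrm{ab}}$, and over the perfect closure of $k((t))$ for $k$ algebraically closed of characteristic $p$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth proper variety over a field $K$.
Koizumi \cite{Koi} proved that $H_0^\A(X)(K)$ is the free abelian group on the set $X(K)/R$ of $R$-equivalence classes.
This reduces the computation of the homology group to that of $X(K)/R$, which is usually hard.
A basic question of Colliot-Th\'el\`ene \cite[Section 10]{CT} asks whether $X(K)/R$ is a single point when $X$ is separably rationally connected and $K$ is a $C_1$ field.

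Over a henselian discretely valued field, Koll\'ar \cite{Kol04} showed that $X(K)/R$ can be read off from the special fiber if that fiber is smooth and separably rationally connected.
The next case is that of a variety which acquires such a reduction over a finite Galois extension.
In characteristic zero, Tian-Zong \cite{TZ} studied this situation by joining fixed points of a cyclic group by an equivariant rational curve.
Their method relies on the tameness of the group action.
In this paper we treat arbitrary Galois groups, over base fields which are deeply ramified.

Let $K$ be a henselian field with a valuation of rank one and residue characteristic $p>0$.
We call $K$ \emph{deeply ramified} if the valuation is not discrete and Frobenius is surjective on $\Ocal_K/p$.
The completion of such a field is perfectoid.
Let $L/K$ be a finite Galois extension with group $G$ and residue field $l$.
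A \emph{good $G$-model} of a smooth projective variety $X$ over $K$ is a smooth projective $\Ocal_L$-model $\Xcal$ of $X_L$ such that the action of $G$ extends to $\Xcal$ and the special fiber $X_0$ is separably rationally connected.
For example, suppose that $\Ocal_K$ contains a field $k$, and let $V$ be smooth, projective and separably rationally connected over $k$.
Then the twist of $V_K$ by any homomorphism $G\to\Aut_k(V)$ has a good $G$-model.

The group $G$ acts semilinearly on $X_0$.
Let $R_G$ be the equivalence relation on $X_0(l)^G$ generated by $\gamma(0)\sim\gamma(\infty)$, where $\gamma\colon\Pbb^1_l\to X_0$ is equivariant for some semilinear action of $G$ on $\Pbb^1_l$ fixing $0$ and $\infty$.

\begin{theorem}[see Theorem \ref{main}]\label{intro1}
Let $K$ be deeply ramified and let $X$ be a smooth projective variety over $K$ with a good $G$-model.
Then reduction induces a bijection
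$$
X(K)/R\cong X_0(l)^G/R_G.
$$
Hence $H_0^\A(X)(K)$ is the free abelian group on $X_0(l)^G/R_G$.
If $G$ is a $p$-group acting trivially on $l$, then this set is the set of $R$-equivalence classes of $l$-points of the fixed scheme $X_0^G$.
\end{theorem}

Thus $X(K)/R$ depends only on the $G$-variety $X_0$.
In particular it is the same in equal and in mixed characteristic, and it is finite if the residue field is finite, as for $K=\Qbb_p(\mu_{p^\infty})$.
Our main application is the following.

\begin{theorem}[see Theorem \ref{trivial}]\label{intro2}
In the situation of Theorem \ref{intro1}, suppose that the residue field of $K$ is algebraically closed and that its value group embeds in $\Qbb$.
Then $X(K)/R$ is a single point, $H_0^\A(X)(K)\cong\Zbb$ and $\CH_0(X)\cong\Zbb$.
\end{theorem}

The theorem applies to the $C_1$ fields $\Qbb_p^{\mathrm{ab}}$, $k((t))^{\mathrm{perf}}$ and $\bigcup_n k((t^{1/n}))$, where $k$ is algebraically closed of characteristic $p$.
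It is only a partial answer to Colliot-Th\'el\`ene's question.
We do not treat varieties without a good $G$-model.
Over $k((t))$ and $\Qbb_p^{\mathrm{nr}}$ themselves, we only prove that two points become $R$-equivalent after adjoining a $p$-power root of a uniformizer (Corollary \ref{discrete}).

Section 2 contains a version of Koll\'ar's lifting theorem for henselian rings which need not be noetherian.
To prove Theorem \ref{intro1}, we apply it to a coarsening of the valuation on an ultrapower of $K$, for which $L/K$ becomes unramified.
This way of removing ramification is due to Jahnke-Kartas \cite{JK}.
For Theorem \ref{intro2} we also need the following geometric input:

\begin{theorem}[see Theorem \ref{chains}]\label{intro3}
Let $k$ be algebraically closed of characteristic $p$, and let $G$ be a finite group having a normal $p$-subgroup with cyclic quotient of order prime to $p$.
If $G$ acts on a smooth projective separably rationally connected variety $V$ over $k$, then $V(k)^G/R_G$ is a single point.
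\end{theorem}

This is proved in Section 3.
The existence of a fixed point is a standard consequence of the theorem of de Jong-Starr \cite{dJS}.
We join two fixed points by an equivariant curve, usually of large genus.
We then degenerate this curve so that its wild covering group acts trivially along the path between the two points.
The components on this path are forced to be rational.

\subsection*{Notations}
We abbreviate ``separably rationally connected'' to SRC; this is a condition on the base change to an algebraic closure.
We use that a smooth projective SRC variety over an algebraically closed field has a very free rational curve through any two given points, which can be taken to be embedded if the dimension is at least three \cite[IV.3.9]{Kol96}.
Valuations are written additively as $v$, except in Section 3, where we use absolute values.

\section{Lifting sections over henselian rings}

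The following lemma is the comb construction of \cite{GHS} and \cite{Kol04}.
We give the proof because we need it for nodal curves and for general henselian base rings.

\begin{lemma}\label{comb}
Let $A$ be a henselian local ring with perfect residue field $\kappa$.
Let $D$ be a flat projective family of nodal curves over $A$, with disjoint sections $c_1,c_2$ in its smooth locus.
Let $Z\to D$ be a smooth quasi-projective morphism which is projective with SRC fibers over a dense open subset $U\subset D_\kappa$.
Let $z_i\in Z(A)$ be points over $c_i$, and suppose that $Z_\kappa\to D_\kappa$ has a section $s_0$ passing through their reductions.
Then $Z\to D$ has a section $s$ over an open neighborhood of $c_1\cup c_2$ such that $s(c_i)=z_i$.
\end{lemma}

\begin{proof}
Replacing $Z$ by $Z\times\Pbb^3$, we may assume that the fibers have dimension at least three.
We may also assume that $U$ is smooth and disjoint from $c_1$ and $c_2$.
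Put $E=s_0^*T_{Z/D}$.

Let $H$ be the $\kappa$-scheme of pairs $(c,h)$, where $c\in U$ and $h\colon\Pbb^1\to Z_c$ is a very free embedding with $h(0)=s_0(c)$.
Taking the derivative at $0$ defines a morphism from $H$ to the total space of $E$.
It is smooth because $H^1(\Pbb^1,h^*T_{Z/D}(-2))=0$, and its image meets the fiber over every point of $U$.

Let $\xi$ be a nonzero section of $E^\vee\otimes\omega_{D_\kappa}(c_1+c_2)$.
The open subset of $H$ where $\xi(c)$ does not vanish on $h'(0)$ dominates a component of $U$.
A morphism of finite type schemes over a field with positive dimensional image has a closed point with the same residue field as its image \cite{Poo}.
Hence this open subset contains a point $(c,h)$ where $c$ is a closed point outside any given finite set and $h$ is defined over $\kappa(c)$.

We enlarge $E$ by allowing a simple pole at $c$ in the direction $h'(0)$.
This replaces $H^0(E^\vee\otimes\omega_{D_\kappa}(c_1+c_2))$ by a proper subspace.
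After finitely many such steps at distinct points, Serre duality shows that the enlarged bundle $E'$ satisfies $H^1(D_\kappa,E'(-c_1-c_2))=0$.

Let $\Gamma\subset Z_\kappa$ be the union of $s_0(D_\kappa)$ and the chosen rational curves, which we call teeth.
It is regularly embedded, and its normal bundle $N$ restricts to $E'$ on $s_0(D_\kappa)$ \cite[Lemma 2.6]{GHS}.
The restriction of $N$ to a tooth contains the normal bundle of that tooth with finite colength, so it is globally generated.
It follows that
$$
H^1(\Gamma,N(-z_1-z_2))=0.
$$
In particular, the Hilbert scheme of proper subschemes of $Z$ is smooth over $A$ at $[\Gamma]$ \cite[I.2]{Kol96}.
This assertion reduces to the noetherian case since all the data are finitely presented.

The morphism $\Gamma\to D_\kappa$ is an isomorphism near $c_1$ and $c_2$.
By properness, flatness and Nakayama's lemma, the same holds for deformations of $\Gamma$.
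Evaluation at $c_1,c_2$ therefore defines a morphism from a neighborhood of $[\Gamma]$ to $Z_{c_1}\times_A Z_{c_2}$.
Its differential at $[\Gamma]$ is the surjection $H^0(N)\to N_{z_1}\oplus N_{z_2}$, so it is smooth there.
Since $A$ is henselian, $[\Gamma]$ lifts to an $A$-point over $(z_1,z_2)$.
The corresponding curve gives the required section.
\end{proof}

\begin{corollary}\label{kollar}
Let $A$ be a henselian valuation ring with perfect residue field, and let $\Ycal$ be a smooth projective $A$-scheme with SRC special fiber.
If $x,y\in\Ycal(A)$ have $R$-equivalent reductions, then they are $R$-equivalent in the generic fiber.
\end{corollary}

\begin{proof}
Rational points of the special fiber lift to $\Ycal(A)$.
We may therefore assume that the reductions are joined by a single, possibly constant, morphism from $\Pbb^1$.
Apply Lemma \ref{comb} to $D=\Pbb^1_A$ and $Z=\Ycal\times_A D$.
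On the generic fiber, the resulting section extends to all of $\Pbb^1$ by properness.
\end{proof}

\section{Equivariant chains of rational curves}

In this section $k$ is algebraically closed of characteristic $p>0$.
We fix a finite group $G$ and a normal $p$-subgroup $P$ such that $G/P$ is cyclic of order $r$ prime to $p$.

\begin{lemma}\label{cover}
There is a $G$-Galois cover $C\to\Pbb^1_k$ which is totally ramified over $t=0$ and \'etale over $\Gm$.
\end{lemma}

\begin{proof}
This is well known.
By the Katz-Gabber extension theorem \cite[Theorem 1.4.1]{Kat}, it suffices to find a surjection onto $G$ from the absolute Galois group $\Pi$ of $k((t))$.
We use induction on $|P|$, the case $P=1$ being Kummer theory.

Let $N\subset P$ be a minimal nontrivial normal subgroup of $G$.
It is an irreducible $\Fbb_p[G/P]$-module.
Choose a surjection $\Pi\to G/N$.
It lifts to $G$ because $H^2(\Pi,N)=0$, and the lifts modulo conjugation by $N$ form a torsor under $H^1(\Pi,N)$.
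With $\theta^r=t$, Artin-Schreier theory gives
$$
H^1(\Pi,N)\cong\Bigl(N\otimes_{\Fbb_p}\bigoplus_{i>0,\ p\nmid i}k\,\theta^{-i}\Bigr)^{G/P}.
$$
This group is infinite, since every character $G/P\to k^\times$ occurs in the sum.
By minimality of $N$, a lift which is not surjective factors through $G/N$.
There are only finitely many such lifts, so some lift is surjective.
\end{proof}

Fix such a cover and let $M/k((t))$ be its completion over $0$.
Then $M^P=k((\theta))$ with $\theta^r=t$.

Put $n=pr-1$ and let $F$ be an algebraic closure of $k(\mu)$.
On the projective line over $F$ with coordinate $u$, consider the function $t$ defined by
\begin{equation}\label{function}
t^{-1}=1+\mu^n u^{-n}(u+1)^{n+1}.
\end{equation}
Let $T$ be the normalization of the pullback of $C$ along this function.
The function $t$ vanishes to order $1$ at $u=\infty$ and to order $n$ at $u=0$.
Both orders are prime to $|G|$.
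Hence $T$ is connected, and it has a single point over each of $\infty$ and $0$.
We denote these two $G$-fixed points by $\alpha$ and $\beta$.

We use both ends of the $\mu$-line.
Near $\mu=0$ we construct morphisms from $T$, and near $\mu=\infty$ we degenerate them to rational chains.

\begin{lemma}\label{existence}
Let $V$ be a smooth projective SRC variety over $k$ with an action of $G$.
Then $V(k)^G\neq\emptyset$.
For any $x,y\in V(k)^G$ there is an equivariant morphism $\varphi\colon T\to V_F$ with $\varphi(\alpha)=x$ and $\varphi(\beta)=y$.
\end{lemma}

\begin{proof}
The morphism $W=(V\times C)/G\to\Pbb^1$ is projective, and over $\Gm$ it is smooth with SRC fibers.
It has a section by \cite{dJS}.
This section corresponds to an equivariant morphism $C\to V$, and the image of the point over $0$ is fixed by $G$.

The points $x,y$ define sections $\sigma_x,\sigma_y$ of $W$.
By N\'eron's smoothening \cite[3.1, Theorem 3]{BLR}, after blowing up in the fibers over $0$ and $\infty$ both sections lie in the smooth locus $Z$ of the morphism to $\Pbb^1$.
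Let $\psi\colon Z\to V/G$ be the natural morphism.

Substitute $a=\mu^nu$ and $b=\mu/u$.
Then $ab=\mu^{n+1}$, and \eqref{function} becomes
$$
t^{-1}=1+a+\sum_{i=0}^{n}\binom{n+1}{i+1}\mu^{n-i}b^i.
$$
This formula defines a morphism to $\Pbb^1$ from the curve $ab=\mu^{n+1}$ in $\Pbb^1\times\Pbb^1$ over $k[[\mu]]$.
Let $D$ be the minimal resolution of that curve.
Its special fiber is a reduced chain of $n+2$ projective lines.
On the two end components we have $t^{-1}=1+a$ and $t^{-1}=1+b^n$, and the $n\geq1$ middle components map to $t=1$.
The sections $c_1=\{a=\infty\}$ and $c_2=\{b=\infty\}$ map to $t=0$.

We define a section of $Z\times_{\Pbb^1}D$ over the special fiber as follows.
On the end component meeting $c_1$ we use $\sigma_x$.
On the adjacent component we use a rational curve in the fiber $Z_1\cong V$ joining $\sigma_x(1)$ to $\sigma_y(1)$.
On the remaining components we use $\sigma_y$.
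Lemma \ref{comb} gives a rational section over the generic fiber of $D$ with values $\sigma_x(0)$ at $c_1$ and $\sigma_y(0)$ at $c_2$.

Over an algebraic closure of $k((\mu))$ containing $F$, this section corresponds to an equivariant morphism $\varphi$ from $T$ to $V$.
Applying $\psi$, we see that $\varphi(\alpha)$ and $\varphi(\beta)$ lie in the orbits of $x$ and $y$.
Hence $\varphi(\alpha)=x$ and $\varphi(\beta)=y$.
The morphisms with these properties form a scheme locally of finite type over $F$.
It is nonempty, so it has an $F$-point.
\end{proof}

Now give $F$ an absolute value which is trivial on $k$ and satisfies $|\mu|>1$, and replace $F$ by its completion.
The residue field is $k$.
For $0<\rho<\infty$, let $\eta_\rho$ be the Gauss point $|u|=\rho$ of the Berkovich projective line over $F$.

\begin{lemma}\label{path}
There is exactly one point $\xi_\rho$ of $T^{\mathrm{an}}$ over $\eta_\rho$.
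If $\rho\in|F^\times|$, then the residue field of $\Hcal(\xi_\rho)$ is a rational function field over $k$.
\end{lemma}

\begin{proof}
Put $H=\Hcal(\eta_\rho)$ and $q=\mu^{n/pr}(u+1)/u$, so that $t^{-1}=1+uq^{pr}$.
In $H$ we have
$$
|uq^{pr}|=|\mu|^n\max(\rho,\rho^{-n})>1.
$$
Thus $|t|<1$ and $k((t))$ embeds in $H$.
The points over $\eta_\rho$ correspond to the factors of $H\otimes_{k((t))}M$.

Since $t^{-1}/u$ is an $r$-th power in $H$, the algebra $H'=H\otimes_{k((t))}k((\theta))$ is the field $H(w)$ with $w^r=u$.
This is the completed residue field of a Gauss point of the $w$-line.
For a suitable choice of $w$ we have
\begin{equation}\label{theta}
\theta^{-1}=wq^p(1+\varepsilon),\qquad|\varepsilon|<1.
\end{equation}

Let $\xi$ be a point over $\eta_\rho$, and let $I\subset P$ be the inertia group of $\Hcal(\xi)/H'$.
We claim that $I=P$.
Otherwise $I$ is contained in a normal subgroup $P_1\subset P$ of index $p$.
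The extension $M^{P_1}/k((\theta))$ is generated by an element $z$ with
$$
z^p-z=\sum_{i=1}^m a_i\theta^{-i},\qquad a_i\in k,\quad a_m\neq0,\quad p\nmid m.
$$
Then $z$ lies in the unramified extension $H''=\Hcal(\xi)^I$ of $H'$, and $|z^p-a_m\theta^{-m}|<|\theta^{-m}|$.
By \eqref{theta}, there is $z_1\in H''$ with $|z_1^p-w^m|<|w|^m$.

If $\rho\notin|F^\times|$, this is impossible, because the value group of $H''$ is $|F^\times|\times|w|^\Zbb$.
If $\rho\in|F^\times|$, the residue field of $H'$ is $k(\bar w)$, where $\bar w$ is the residue of a constant multiple of $w$.
The inequality then says that $\bar w^m$ is a $p$-th power in a finite separable extension of $k(\bar w)$, which is again impossible.
This proves the claim.

Consequently $[\Hcal(\xi):H]=|G|$, so $\xi$ is the only point over $\eta_\rho$.
Moreover, the residue extension of $\Hcal(\xi)/H'$ is purely inseparable.
A finite purely inseparable extension of $k(\bar w)$ has the form $k(\bar w^{1/p^j})$, which proves the second statement.
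\end{proof}

\begin{theorem}\label{chains}
Let $V$ be a smooth projective SRC variety over $k$ with an action of $G$.
Then $V(k)^G/R_G$ is a single point.
\end{theorem}

\begin{proof}
The set is nonempty by Lemma \ref{existence}.
Given $x,y\in V(k)^G$, take $\varphi$ as in that lemma.
The points $\eta_\rho$, together with $\infty$ and $0$, form an arc.
By Lemma \ref{path}, its preimage $J\subset T^{\mathrm{an}}$ maps bijectively onto it, hence homeomorphically by compactness.
Thus $J$ is an arc from $\alpha$ to $\beta$, and $G$ fixes it pointwise.

Choose a semistable model of $T$ with smooth components such that $\alpha$ and $\beta$ reduce to distinct smooth points and $\varphi$ extends to a morphism to $V_{\Ocal_F}$.
The complement of the skeleton of this marked model is a disjoint union of open discs, each attached at one point \cite{BPR}.
Hence $J$ lies in the skeleton.
It determines a chain of components $T_1,\dots,T_s$ of the special fiber, joining the reduction of $\alpha$ to that of $\beta$.

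Each $T_j$ corresponds to a point $\xi_\rho$, so it is a projective line by Lemma \ref{path}.
The group $G$ fixes $\xi_\rho$ and therefore acts on $T_j$.
It fixes the two points of $T_j$ given by the two directions of $J$ at $\xi_\rho$.
The morphism $T_j\to V$ is the reduction of the equivariant morphism $\Spec\Hcal(\xi_\rho)\to V$, so it is equivariant.
These morphisms form a chain from $x$ to $y$.
\end{proof}

\section{Main result}

Let $K$ be a henselian field with a valuation of rank one and residue characteristic $p$.
Let $L/K$ be a finite Galois extension with group $G$ and residue field $l$.
Let $X$ be a smooth projective variety over $K$ with a good $G$-model $\Xcal$, whose special fiber is $X_0$.
By properness $X(K)=\Xcal(\Ocal_L)^G$, so there is a reduction map $X(K)\to X_0(l)^G$.

\begin{lemma}\label{reduction}
Reduction induces a map $X(K)/R\to X_0(l)^G/R_G$.
\end{lemma}

\begin{proof}
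Let $\gamma\colon\Pbb^1_K\to X$ be a morphism, and embed $\Xcal$ in $\Pbb^N_{\Ocal_L}$.
Over $L$, the morphism $\gamma$ is given by $\sum_{j=0}^d a_ju^j$ with $a_j\in L^{N+1}$, where $a_0$ and $a_d$ represent $\gamma(0)$ and $\gamma(\infty)$.
Write $v(a_j)$ for the least valuation of a coordinate of $a_j$, and consider the Newton polygon of the points $(j,v(a_j))$.

Each edge of the polygon determines a Gauss valuation on $L(u)$.
This valuation is $G$-invariant because $G$ fixes $u$.
Its residue field is $l(z)$, where $z$ is the residue of $u^e/c$ for some $e\geq1$ and $c\in L^\times$.
An element $\sigma\in G$ multiplies $z$ by the residue of $c/\sigma(c)$.
The reduction of $\gamma$ at this valuation is therefore an equivariant morphism $\Pbb^1_l\to X_0$, for an action fixing $0$ and $\infty$.
Its values at $0$ and $\infty$ are the reductions of the points $[a_j]$ belonging to the two vertices of the edge.
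The successive edges give a chain between the reductions of $\gamma(0)$ and $\gamma(\infty)$.
\end{proof}

From now on we assume that $K$ is deeply ramified.

\begin{lemma}\label{almost}
For every $\sigma\in G\setminus\{1\}$ and every real $\epsilon>0$, there is $b\in\Ocal_L$ with $v(\sigma b-b)<\epsilon$.
\end{lemma}

\begin{proof}
Completion does not change $G$, and $\Ocal_L$ is dense in its completion.
We may therefore assume that $K$ is perfectoid.
By almost purity for perfectoid fields (\cite[Section 6.6]{GR}, \cite[Theorem 7.9]{Sch}), $\Ocal_L$ is almost \'etale over $\Ocal_K$.
In particular, if $e\in L\otimes_KL$ is the diagonal idempotent and $\varpi\in K$ satisfies $0<v(\varpi)<\epsilon$, then $\varpi e=\sum a_i\otimes b_i$ with $a_i,b_i\in\Ocal_L$.
We get $\sum a_i(b_i-\sigma b_i)=\varpi$, so one of the $b_i$ has the required property.
\end{proof}

Let $K^*$ and $L^*$ be the ultrapowers of $K$ and $L$ for a nonprincipal ultrafilter on $\mathbb{N}$.
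Then $L^*=L\otimes_KK^*$ is Galois over $K^*$ with group $G$.
For $z\in L^*$, let $\st v(z)\in\Rbb\cup\{\pm\infty\}$ be the limit, along the ultrafilter, of the valuations of a sequence representing $z$.
Put
$$
B=\{z\in L^*\mid\st v(z)\geq0\},\qquad A=B\cap K^*=B^G.
$$
These are valuation rings with fraction fields $L^*$ and $K^*$.
We denote their residue fields by $\lambda$ and $\kappa$.
The maximal ideal of $B$ is $\{z\mid\st v(z)>0\}$.
Hence $\Ocal_L\to B$ is a local homomorphism, and it induces a $G$-equivariant embedding $l\to\lambda$.

\begin{lemma}[cf.\ \cite{JK}]\label{coarse}
The ring $A$ is henselian and $\kappa$ is perfect.
The extension $B/A$ is finite \'etale and Galois with group $G$.
\end{lemma}

\begin{proof}
The ultrapower $\Ocal_{K^*}$ is a henselian valuation ring, and $A$ is a localization of it.
A coarsening of a henselian valuation is henselian \cite[Corollary 4.1.4]{EP}.
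The field $\kappa$ is the fraction field of a quotient of $\Ocal_{K^*}/p$, on which Frobenius is surjective.
Hence $\kappa$ is perfect.

By Lemma \ref{almost}, for every $\sigma\neq1$ there is $b\in B$ such that $\sigma b-b$ is a unit of $B$.
The last statement follows from this by \cite[Theorem 1.3]{CHR}.
\end{proof}

\begin{theorem}\label{main}
Reduction induces a bijection $X(K)/R\cong X_0(l)^G/R_G$, and $H_0^\A(X)(K)$ is the free abelian group on this set.
If $G$ is a $p$-group acting trivially on $l$, then $X(K)/R\cong X_0^G(l)/R$.
\end{theorem}

\begin{proof}
By Lemma \ref{coarse} and Galois descent, $\Xcal\otimes_{\Ocal_L}B$ descends to a smooth projective $A$-scheme $\Ycal$.
Its generic fiber is $X_{K^*}$.
Its special fiber $Y$ satisfies $Y_\lambda\cong X_0\otimes_l\lambda$, so $Y$ is SRC and
$$
X_0(l)^G\subset X_0(\lambda)^G=Y(\kappa).
$$

We first prove surjectivity.
A point $\bar x\in X_0(l)^G$ lifts to $x^*\in\Ycal(A)\subset X(K^*)$ by Hensel's lemma.
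Choose an affine neighborhood of $\bar x$ in $\Xcal$, with coordinates $f_1,\dots,f_m$ vanishing at $\bar x$.
Then $\st v(f_j(x^*))>0$ for all $j$.
Thus, in a sequence of points of $X(K)$ representing $x^*$, almost all terms reduce to $\bar x$.

Next let $x,y\in X(K)$ have $R_G$-equivalent reductions.
An equivariant morphism $\Pbb^1_l\to X_0$ as in the definition of $R_G$ descends, after base change to $\lambda$, to a morphism from a $\kappa$-form of $\Pbb^1$ to $Y$.
The points $0$ and $\infty$ descend as well, so this form is $\Pbb^1_\kappa$.
Hence $x$ and $y$, viewed in $\Ycal(A)$, have $R$-equivalent reductions in $Y(\kappa)$.
By Corollary \ref{kollar}, they are $R$-equivalent over $K^*$.
The existence of a chain between $x$ and $y$ of given length and degrees is a first-order statement with parameters in $K$.
By \L o\'s's theorem, $x$ and $y$ are $R$-equivalent over $K$.
This proves injectivity, and the description of $H_0^\A(X)(K)$ follows from \cite{Koi}.

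Finally, an $l$-linear action on $\Pbb^1_l$ fixing $0$ and $\infty$ is given by a character $G\to l^\times$.
If $G$ is a $p$-group, this character is trivial.
The equivariant morphisms are then exactly the morphisms to $X_0^G$.
\end{proof}

\begin{theorem}\label{trivial}
Suppose in addition that the residue field of $K$ is algebraically closed and that $v(K^\times)$ embeds in $\Qbb$.
Then $X(K)/R$ is a single point, $H_0^\A(X)(K)\cong\Zbb$, and $\deg\colon\CH_0(X)\to\Zbb$ is an isomorphism.
\end{theorem}

\begin{proof}
The group $G$ acts trivially on $l$.
Its wild inertia subgroup $P$ is a normal $p$-subgroup, and $G/P\cong\Hom(v(L^\times)/v(K^\times),l^\times)$ \cite[Section 5.3]{EP}.
Finite subquotients of $\Qbb$ are cyclic, so $G/P$ is cyclic of order prime to $p$.
The first two statements follow from Theorems \ref{chains} and \ref{main}.

Every finite extension $K'/K$ satisfies the same hypotheses \cite[Theorem 3.7]{Sch}, and $\Xcal\otimes\Ocal_{LK'}$ is a good $\Gal(LK'/K')$-model of $X_{K'}$.
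Fix $x\in X(K)$.
A closed point of $X$ with residue field $K'$ defines a $K'$-point, which is $R$-equivalent to $x$.
Pushing forward, we see that the closed point is rationally equivalent to $[K':K]\,x$.
\end{proof}

Some condition on the value group is necessary.
If $p\neq2$ and $v(a),v(b)$ are independent in $v(K^\times)/2v(K^\times)$, then the conic attached to the quaternion algebra $(a,b)$ has a good $(\Zbb/2)^2$-model but no rational point.

We end with the consequence for discretely valued fields.

\begin{corollary}\label{discrete}
Let $K_0$ be a henselian discretely valued field with uniformizer $\pi$ and algebraically closed residue field of characteristic $p$.
Let $X$ be a smooth projective variety over $K_0$ with a good $G$-model.
Then any two points of $X(K_0)$ are $R$-equivalent over $K_0(\pi^{1/p^a})$ for some $a\geq0$.
\end{corollary}

\begin{proof}
Choose a compatible system of roots of $\pi$ and put $K_\infty=\bigcup_aK_0(\pi^{1/p^a})$.
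Its completion $K$ satisfies the hypotheses of Theorem \ref{trivial}, and good models are preserved by base change.
In mixed characteristic $\Ocal_{K_\infty}/p=\Ocal_K/p$, so Theorem \ref{trivial} applies directly to $K_\infty$.

In equal characteristic $K_\infty$ may be imperfect, but the proofs above still apply to it.
Indeed, Lemma \ref{almost} uses only the completion.
The field $\kappa$ in Lemma \ref{coarse} is perfect because it is the fraction field of a quotient of the ultrapower of $\Ocal_{K_\infty}/\pi$, on which Frobenius is surjective.
These are the only properties of the base field, besides being henselian, that were used in the proof of Theorem \ref{main}.

In either case the two points are $R$-equivalent over $K_\infty$.
A chain joining them is defined over some $K_0(\pi^{1/p^a})$.
\end{proof}

\end{document}
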